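# Uniqueness of Schwarzschild–de Sitter without equal masses, and area bounds for individual horizons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borghini and Mazzieri proved area bounds and a uniqueness theorem for static vacuum solutions with positive cosmological constant. Their uniqueness theorem, and its improvement with Chruściel, are three-dimensional and assume that two virtual masses are equal. We remove this assumption when there is one black hole. Under equal masses, we prove uniqueness in all dimensions. We also extend the area bound, with rigidity, to horizons whose surface gravity is not maximal. The new tools are a maximum principle for the sectional curvature of the optical metric and a comparison theorem for a complete conformal metric.

## 1. Introduction

### Setting

A *static solution* is a compact connected orientable Riemannian manifold $(M^n,g)$, $n\ge3$, with nonempty boundary, together with a smooth function $u$ such that
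$$u\,\mathrm{Ric}=\nabla^2u+nug,\qquad \Delta u=-nu,\qquad u>0\text{ in }\operatorname{int}M,\qquad u=0\text{ on }\partial M.\tag{1}$$
We normalize $\max u=1$ and write $\ell=n-1$.

The components $S$ of $\partial M$ are the *horizons*. They are totally geodesic, and the *surface gravity* $\kappa(S)=|\nabla u|_S$ is a positive constant. Let $\mathrm{MAX}=\{u=1\}$. The components of $M\setminus\mathrm{MAX}$ are the *regions*. Each region $N$ contains a horizon, because $u$ is superharmonic. We set $\kappa(N)=\max_{S\subset N}\kappa(S)$.

Let $(B^{\ell},g_B)$ be closed, connected and orientable, with $\mathrm{Ric}_B=(n-2)g_B$. There are two kinds of models.

* The *Kottler solutions* are $g=dr^2/V+r^2g_B$ and $u^2=V/\max V$, between the two positive zeros of $V=1-r^2-2mr^{2-n}$. Here $0<m<m_{\max}=\sqrt{(n-2)^{n-2}/n^n}$. For $n=3$ these are the Schwarzschild–de Sitter solutions.
* The *Nariai solutions* are $g=\frac1n(dt^2+(n-2)g_B)$ and $u=\sin t$, with $0\le t\le\pi$. They are assigned mass $m_{\max}$ and radius $r=\sqrt{(n-2)/n}$.

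We call a solution *standard* if it is a model, or the quotient of a Nariai solution by an involution exchanging its two halves.

For each $\kappa>1$ there is, up to the choice of $B$, exactly one model half whose horizon has surface gravity $\kappa$ [BM, §1.2]. It is an inner Kottler half if $\kappa>\sqrt n$, a Nariai half if $\kappa=\sqrt n$, and an outer Kottler half if $\kappa<\sqrt n$. Denote its mass by $m(\kappa)$ and its horizon radius by $r(\kappa)$. Its boundary $\{u=1\}$ has radius and outward principal curvature
$$r_0(\kappa)=\big((n-2)m(\kappa)\big)^{1/n},\qquad k(\kappa)=\operatorname{sgn}(\kappa-\sqrt n)\sqrt{r_0(\kappa)^{-2}-\tfrac n{n-2}}.\tag{2}$$

Following [BM], a solution is *two-sided* if it has exactly two regions $M_\pm$, and $\kappa_\pm=\kappa(M_\pm)$ satisfy $\kappa_+\le\sqrt n\le\kappa_-$. Its *virtual masses* are $m_\pm=m(\kappa_\pm)$. An *interface* is a hypersurface component of $\mathrm{MAX}$ with $M_+$ on one side and $M_-$ on the other. An interface always exists (Lemma 1), and $\kappa_+>1$ (Proposition 3).

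### Previous results

**Uniqueness.** Borghini and Mazzieri [BM, Theorem 1.9] proved that a three-dimensional two-sided solution is Schwarzschild–de Sitter or Nariai if $m_+=m_-$ and $M_+$ has one horizon. Borghini, Chruściel and Mazzieri [BCM, Theorem 1.1] removed the second hypothesis for $m_\pm<m_{\max}$, but kept the first. The inequality $m_-\le m_+$ always holds [BM, BCM]. In higher dimensions, [BCM, Theorem 1.2] gives uniqueness if a hypersurface in $\mathrm{MAX}$ is assumed to be umbilic and Einstein.

An earlier four-page note [LR] announces uniqueness under a regularity assumption on the maximal level set. I know of no complete version of its argument, and it is not used here.

Some hypothesis is necessary, since solutions with many horizons have recently been constructed [O, LR2, McC].

**Area.** By [BM, Theorems 1.4 and 1.5], inequality (3) below holds for a horizon that has the largest surface gravity in its region. Rigidity is proved there when it is the only horizon of that region. In McCormick's perturbations of Schwarzschild–de Sitter [McC], $\mathrm{MAX}$ does not separate the horizons, so this bound applies neither to the cosmological horizon nor to the large black hole. Three-dimensional area bounds of other kinds are in [A, F].

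### New results

**Theorem A.** *Let $(M^3,g,u)$ be two-sided.*

1. *Every interface is a sphere with Gauss curvature $K\ge3$. It is convex as a boundary of $M_-$.*
2. *We have $\sum_{S\subset M_-}\kappa(S)|S|\ge4\pi\kappa_-\,r(\kappa_-)^2$, with equality only for Schwarzschild–de Sitter and Nariai.*
3. *If $M_-$ has only one horizon, then the solution is Schwarzschild–de Sitter or Nariai.*

Nothing is assumed about the virtual masses, the topology of the interface, or the number of horizons of $M_+$.

**Theorem B.** *In every dimension $n\ge3$, a two-sided solution with $m_+\le m_-$ is a Kottler or Nariai solution.*

This contains [BM, Theorem 1.9] and [BCM, Theorem 1.1].

**Theorem C.** *Let $S$ be any horizon of a static solution, with $\kappa=\kappa(S)>1$. Then the lowest eigenvalue of $-2\Delta_S+R_S$ is at least $(n-1)(n-2)/r(\kappa)^2$. In particular,*
$$|S|\le\frac{r(\kappa)^2}{(n-1)(n-2)}\int_SR_S,\tag{3}$$
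*which for $n=3$ reads $|S|\le4\pi r(\kappa)^2$. Equality holds in (3) if and only if the solution is standard. Moreover, $S$ is a stable minimal hypersurface if $\kappa\ge\sqrt n$, and strictly stable if $\kappa>\sqrt n$.*

The following consequence does not mention masses or surface gravities.

**Corollary D.** *A three-dimensional static solution with exactly two horizons, one of them unstable, is Schwarzschild–de Sitter if and only if $\mathrm{MAX}$ has positive area.*

**Scope.** For $n\ge5$, Theorem A(3) is false and the mass hypothesis of Theorem B cannot be dropped (Section 6). I do not settle Theorem A(3) for $n=4$. Nor do I settle the three-dimensional case in which $M_-$ has several horizons and $m_-<m_+$.

## 2. Preliminaries

The scalar curvature of $g$ is $n\ell$. Both $g$ and $u$ are analytic in the interior, and also up to the horizons in Gaussian coordinates [Ch].

A hypersurface $\Gamma$ with unit normal $\nu$ has shape operator $A=\nabla\nu$ and mean curvature $H=\operatorname{tr}A$. By (1),
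$$\Delta_\Gamma u=-u\,\mathrm{Ric}_{\nu\nu}-H\,\partial_\nu u.\tag{4}$$
In Gaussian coordinates $g=ds^2+g_s$, we have $A=\frac12g_s^{-1}\partial_sg_s$. The Gauss and Riccati equations, with (1) and (4), give
$$\partial_sA+(H+u_s/u)A=\mathrm{Ric}_{g_s}-nI-u^{-1}\nabla^2_{g_s}u,\tag{5}$$
$$u_{ss}+Hu_s+\Delta_{g_s}u=-nu,\tag{6}$$
$$u\,\partial_s(H/u)=-|A|^2+u^{-1}\Delta_{g_s}u.\tag{7}$$

Versions of the next two lemmas appear in [BM, BCM].

**Lemma 1.** *Each component of $\mathrm{MAX}$ is either a closed analytic hypersurface or an analytic set of codimension at least two. A two-sided solution has an interface.*

*Proof.* At a point of $\mathrm{MAX}$ we have $\Delta u=-n$, so $\partial_1^2u\ne0$ in suitable analytic coordinates. Locally, $\mathrm{MAX}$ lies in the connected analytic hypersurface $\{\partial_1u=0\}$. It is either the whole hypersurface or a proper analytic subset of it. Both alternatives are open conditions on $\mathrm{MAX}$, which proves the first claim.

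Components of codimension at least two do not disconnect $M$. So some hypersurface component must have different regions on its two sides. ∎

**Lemma 2.** *Suppose an open subset of $M$ is isometric to a slab $I\times B$ of a model $M_0$, by an isometry preserving $u$. Then $M$ is standard.*

*Proof.* Fix a slice $B_0$ of the slab on which $0<u<1$. Extend the isometry along the geodesics normal to $B_0$. By analyticity, the extension preserves the metric and $u$ as long as these geodesics stay in the interior. Hence they reach $\partial M$ exactly when the model geodesics reach $\partial M_0$. We obtain a Riemannian covering $M_0\to M$ that is injective on $B_0$.

The level set of $u$ containing $B_0$ has one other slice $B_1$. In a Kottler solution, $\mathrm{Ric}_{\nu\nu}=\ell(1-(n-2)mr^{-n})$ distinguishes $B_0$ from $B_1$, so the degree is one. In a Nariai solution, $B_0$ and $B_1$ have equal area. So either the degree is one, or it is two and the deck involution exchanges them. ∎

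### Comparison profiles

For parameters $\kappa>0$ and $\sigma>-1/\kappa$, define functions of $\lambda\ge0$ by
$$j=1+\sigma\lambda,\quad \xi=\frac\sigma j,\quad w_0=j^{-\ell}\Big(\kappa-n\int_0^\lambda j^\ell\Big),\quad y=\xi w_0,\quad F=2\int_0^\lambda w_0 .$$
A prime always denotes $d/d\lambda$. Direct calculation gives
$$\xi'=-\xi^2,\quad w_0'=-n-\ell y,\quad y'=-n\xi(1+y),\quad 1+y=(1+\sigma\kappa)j^{-n}>0.\tag{8}$$
The function $w_0$ is positive up to a first zero $\lambda_*$, at which $j>0$ and $w_0'=-n$. We call $\Phi(\kappa,\sigma)=F(\lambda_*)$ the *height* of the profile. It is smooth in the parameters, and
$$\partial_\sigma\Phi<0.\tag{9}$$
Indeed, $\omega=\partial_\sigma w_0$ solves $\omega'+\ell\xi\omega=-\ell w_0/j^2$ with $\omega(0)=0$. So $\omega<0$ on $(0,\lambda_*]$, and $\partial_\sigma\Phi=2\int_0^{\lambda_*}\omega<0$.

We regard $j,\xi,w_0,y$ as functions of $u$ through $u^2=F(\lambda)$, so that $d\lambda/du=u/w_0$. They are smooth in the parameters and in $u^2\in[0,\Phi)$. Replacing $(\kappa,\sigma)$ by $(t\kappa,\sigma/t)$ replaces $w_0(u)$ by $tw_0(u/t)$ and $\Phi$ by $t^2\Phi$.

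In the model half with surface gravity $\kappa>1$, put $\lambda=\int u\,ds$, where $s$ is the distance from the horizon. The radius is affine in $\lambda$, so $r/r(\kappa)=1+\sigma\lambda$ for some $\sigma=\sigma(\kappa)$, which has the sign of $\kappa-\sqrt n$. By (6), this half is
$$g=d\lambda^2/F+j^2g_S,\qquad u^2=F,\qquad|\nabla u|=w_0.$$
We call $(\kappa,\sigma(\kappa))$ the *model profile*. Its height is $1$. Evaluating (5) at the horizon gives
$$n+2\kappa\sigma(\kappa)=(n-2)/r(\kappa)^2.\tag{10}$$

## 3. The mean curvature of MAX, and Theorem B

**Proposition 3.** *Let $\Sigma$ be an orientable hypersurface component of $\mathrm{MAX}$, and let $N$ be the region on one side of it. Let $H$ be the mean curvature of $\Sigma$ for the normal pointing away from that side. Then $\kappa=\kappa(N)>1$, and:*

*(a) $H\le\ell\,k(\kappa)$. If equality holds at a single point, the solution is standard.*

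*(b) $\sum_{S\subset N}\kappa(S)|S|\ge\kappa\,\big(r(\kappa)/r_0(\kappa)\big)^{\ell}\,|\Sigma|$.*

The inequalities come from [BM, BCM], whose gradient comparison is related to that of [CS]. The new point is the equality statement. We prove everything.

*Proof.* Put $W=|\nabla u|^2$, and let $s$ be the distance from $\Sigma$ on the chosen side. By (6),
$$u=1-\tfrac n2s^2-\tfrac n6Hs^3+O(s^4),\qquad W=2n(1-u)+\tfrac23n^2Hs^3+O(s^4).\tag{11}$$
From (1) and the contracted Bianchi identity,
$$\operatorname{div}\big(u^{-1}\nabla(W+u^2)\big)=2u|\mathrm{Ric}-\ell g|^2\ge0.$$
If $\kappa\le1$, the maximum principle would give $W+u^2\le1$ in $N$, contradicting (11). So $\kappa>1$.

**Step 1: a differential inequality.** For any profile, put
$$P=W-w_0^2,\qquad a=\tfrac12\partial_u(w_0^2)=-u(n+\ell y).$$
Work at a point where $u$, $W$ and $w_0$ are positive. With $\nu=\nabla u/|\nabla u|$, we have $\nabla^2u(\nu,\nu)=a+\delta$, where $\delta=\langle\nabla P,\nabla u\rangle/(2W)$. Bochner's formula gives
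$$\tfrac12\Delta P=|\nabla^2u|^2+W(a+\delta)/u+nua-W\partial_ua .$$
Also,
$$|\nabla^2u|^2\ge(a+\delta)^2+\frac{(nu+a+\delta)^2}{\ell}\ge a^2+\frac{(nu+a)^2}\ell-2nu(1+y)\delta.\tag{12}$$
By (8),
$$\frac au-\partial_ua=-\frac{n\ell u^2\xi(1+y)}{w_0},\qquad a^2+\frac{(nu+a)^2}{\ell}+nua=n\ell u^2y(1+y).$$
Combining these,
$$\Delta P\ge\langle b,\nabla P\rangle-\frac{2n\ell u^2\xi(1+y)}{w_0}P,\qquad b=\Big(\frac1u-\frac{2nu(1+y)}W\Big)\nabla u.\tag{13}$$

**Step 2: the gradient estimate.** From now on use the model profile of $\kappa$. For $t>1$, the function $P_t=W-t^2w_0(u/t)^2$ is negative on the horizons of $N$ and on $\mathrm{MAX}$. For large $t$ it is negative on all of $\overline N$.

Suppose $\max_{\overline N}P_t=0$ for some $t>1$. At the zeros of $P_t$ we have $W>0$. By (13) for the profile $(t\kappa,\sigma/t)$ and the strong maximum principle, the zero set is open and closed in $N$. This is impossible. Letting $t\downarrow1$ gives $P\le0$ in $N$.

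Apply (11) to both $M$ and the model. At equal values of $u$, the two distances agree up to $O(s^2)$. Hence
$$P=\tfrac23n^2\big(H-\ell k(\kappa)\big)s^3+O(s^4),\tag{14}$$
and so $H\le\ell k(\kappa)$.

**Step 3: equality.** In a thin collar $0<s<s_0$, both $\sqrt W$ and $w_0$ equal $ns+O(s^2)$, and $y=O(s)$. Thus $b=\frac2s\nabla s+O(1)$. By (13), for a large constant $C$ the function $Z=-P\ge0$ satisfies
$$\mathcal LZ\le0,\qquad\mathcal L=\Delta-\langle b,\nabla\,\cdot\,\rangle-C/s.$$
So in the collar either $Z>0$ or $Z\equiv0$.

Suppose $Z>0$. The barrier $\beta=s^3+s^{7/2}$ satisfies $\mathcal L\beta=\frac74s^{3/2}+O(s^2)$, which is positive for $0<s\le s_1$ if $s_1$ is small. Choose $\varepsilon>0$ with $Z\ge\varepsilon\beta$ on $\{s=s_1\}$. Both functions vanish at $s=0$, and $Z-\varepsilon\beta$ cannot have a negative interior minimum. Hence $Z\ge\varepsilon s^3$ for $s\le s_1$. By (14), $H<\ell k(\kappa)$ everywhere on $\Sigma$.

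Equality at one point therefore forces $P\equiv0$ in the collar. Then $|\nabla u|=w_0(u)$, so the level sets are parallel. Equality holds in (12), so they are umbilic, with the model principal curvature $u\xi$. The collar is thus $d\lambda^2/F+j^2\bar g$ for a fixed metric $\bar g$, with $u^2=F$. By (5), $\bar g$ is Einstein with the model constant. Lemma 2 completes the proof of (a).

**Step 4: flux.** Since $(j^\ell w_0)'=-nj^\ell$,
$$\operatorname{div}\frac{\nabla u}{j^\ell w_0}=\frac{nuP}{j^\ell w_0^3}\le0.$$
Integrating over $N\cap\{u\le t\}$, for a regular value $t<1$, gives
$$\int_{N\cap\{u=t\}}\frac{|\nabla u|}{j^\ell w_0}\le\frac1\kappa\sum_{S\subset N}\kappa(S)|S|.$$
Let $t\uparrow1$. By (11), the part of the level set in the collar converges to $\Sigma$ in $C^1$. On it, $|\nabla u|/w_0\to1$ and $j\to r_0(\kappa)/r(\kappa)$. This proves (b). ∎

**Proof of Theorem B.** Let $H$ be the mean curvature of an interface for the normal pointing into $M_+$. Proposition 3(a), applied on both sides, gives
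$$\ell\,|k(\kappa_+)|\le H\le\ell\,k(\kappa_-).$$
By (2), $|k|$ decreases with the mass. So $m_+\le m_-$ forces equality, and the solution is standard. The Nariai quotients are excluded because they have only one region. ∎

## 4. A curvature maximum principle, and Theorem A

In this section $n=3$. Define the continuous function
$$Q=|\nabla u|^2+3u^2+2u\max_{|X|=1}\nabla^2u(X,X).$$

**Proposition 4.** *If $Q$ attains its maximum over a connected open subset of $\operatorname{int}M$, then it is constant there.*

The conformal change formula shows that $-Q$ is the least sectional curvature of the optical metric $u^{-2}g$. Since $Q=\kappa(S)^2$ on each horizon, every three-dimensional static solution satisfies
$$\sec(u^{-2}g)\ge-\max_S\kappa(S)^2.$$

In the proof we choose the derivative of a test vector field, as in Andrews' refinement [An] of Hamilton's tensor maximum principle.

*Proof.* Put $E=\mathrm{Ric}-2g$, $q=\nabla u/u$ and $L=\Delta+\nabla_q$. The tensor $E$ is trace-free and divergence-free. By (1),
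$$\nabla^2u=u(E-g),\qquad\nabla q=E-g-q\otimes q,$$
$$\operatorname{div}q=-3-|q|^2,\qquad\operatorname{div}(Eq)=|E|^2-E(q,q).$$
In dimension three the curvature tensor is determined by the Schouten tensor $E+\frac12g$. Differentiating $\nabla^2u=u(E-g)$ and using the Ricci identity gives
$$C_{ijk}:=\nabla_iE_{jk}-\nabla_jE_{ik}=2(q_jE_{ik}-q_iE_{jk})+(Eq)_jg_{ik}-(Eq)_ig_{jk}.\tag{15}$$

Fix an interior point $x$. Let $e_1,e_2,e_3$ be an orthonormal eigenbasis of $E$ at $x$, with eigenvalues $\mu_1\le\mu_2\le\mu_3=\mu$. The plane orthogonal to $e_i$ has sectional curvature $1-\mu_i$.

**Step 1: the equation for $E$.** We have $(\Delta E)_{33}=\nabla_i\nabla_3E_{i3}+\nabla_iC_{i33}$, summing over $i$. Commuting derivatives and using $\operatorname{div}E=0$,
$$\nabla_i\nabla_3E_{i3}=(1-\mu_2)(\mu-\mu_1)+(1-\mu_1)(\mu-\mu_2)=3\mu+\mu^2+2\mu_1\mu_2.$$
By (15),
$$\begin{aligned}
\nabla_iC_{i33}&=2\mu\nabla_3q_3-2\mu\operatorname{div}q-2\nabla_qE_{33}+\nabla_3(Eq)_3-\operatorname{div}(Eq),\\
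\nabla_3(Eq)_3&=\mu\nabla_3q_3+\nabla_qE_{33}-q_iC_{i33},\\
q_iC_{i33}&=3\mu q_3^2-2\mu|q|^2-E(q,q).
\end{aligned}$$
Since $\nabla_3q_3=\mu-1-q_3^2$, these combine to
$$(LE)_{33}=6\mu+4\mu^2+2\mu_1\mu_2-|E|^2+4\mu|q|^2+2E(q,q)-6\mu q_3^2.\tag{16}$$

**Step 2: an auxiliary tensor.** Let $c=Q(x)$, and put
$$Y=\frac{c-|\nabla u|^2-u^2}{2u^2},\qquad T=Yg-E.$$
Then
$$\nabla Y=-Eq-2Yq,\qquad LY=6Y-|E|^2+4Y|q|^2+2E(q,q).$$
At $x$ we have $Y=\mu$. Hence $Te_3=0$, $T_{11}+T_{22}=3\mu$ and $T_{11}T_{22}=2\mu^2+\mu_1\mu_2\ge0$. Using (16) and $\operatorname{div}T=\nabla Y$, we find at $x$
$$(LT)_{33}=-2T_{11}T_{22}+6\mu q_3^2,\qquad(\operatorname{div}T)_3=-3\mu q_3.\tag{17}$$

**Step 3: a support function.** Choose a unit vector field $X$ near $x$ such that, at $x$,
$$X=e_3,\qquad\nabla_1X=q_3e_1,\qquad\nabla_2X=q_3e_2,\qquad\nabla_3X=0.$$
Put $\phi=T(X,X)$. Because $Te_3=0$, at $x$ we have $\phi=0$ and $\nabla_3\phi=\nabla_3T_{33}$, and the second derivatives of $X$ do not contribute to $L\phi$. By (17),
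$$\begin{aligned}
L\phi&=(LT)_{33}+4q_3(\nabla_1T_{13}+\nabla_2T_{23})+2q_3^2(T_{11}+T_{22})\\
&=-2T_{11}T_{22}+6\mu q_3^2+4q_3(-3\mu q_3-\nabla_3\phi)+6\mu q_3^2\\
&=-2T_{11}T_{22}-4q_3\nabla_3\phi.
\end{aligned}$$
The smooth function
$$Q_X=c-2u^2\phi=|\nabla u|^2+3u^2+2u\nabla^2u(X,X)$$
satisfies $Q_X\le Q$, with equality at $x$. At $x$,
$$\Delta Q_X-\langle3q-4q_3e_3,\nabla Q_X\rangle=4u^2T_{11}T_{22}\ge0.$$
The drift has norm at most $3|q|$, which is locally bounded.

Thus $Q$ is a subsolution, in the sense of support functions, of a Laplace operator with locally bounded drift. The Hopf–Calabi strong maximum principle [Ca] says that such a function is constant if it attains an interior maximum. ∎

**Proof of Theorem A.** (1) On $\mathrm{MAX}$ we have $\nabla^2u\le0$, so $Q\le3$. On the horizons of $M_+$ we have $Q\le\kappa_+^2\le3$. By Proposition 4, $Q\le3$ on $M_+$.

Let $\Sigma$ be an interface, with shape operator $A$ for the normal $\nu$ pointing into $M_+$. Let $s$ be the distance from $\Sigma$ in $M_+$. Take a unit vector $X\in T\Sigma$ and transport it parallel along the normal geodesic. By (11),
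$$|\nabla u|^2+3u^2=3+O(s^3),\qquad\nabla^2u(X,X)=-3s\langle AX,X\rangle+O(s^2).$$
Therefore
$$3\ge Q\ge3-6s\langle AX,X\rangle+O(s^2),$$
and so $A\ge0$.

On $\Sigma$ we have $\mathrm{Ric}_{\nu\nu}=u_{ss}+3=0$. The Gauss equation gives $K=3+\det A\ge3$. As $\Sigma$ is orientable, it is a sphere.

(2) Write $k,r_0,r$ for the values at $\kappa_-$. Part (1) and Proposition 3(a) give $0\le H\le2k$. By formula (2), $K\le3+H^2/4\le3+k^2=r_0^{-2}$. Gauss–Bonnet and Proposition 3(b) now give
$$4\pi=\int_\Sigma K\le\frac{|\Sigma|}{r_0^2}\le\frac1{\kappa_-r^2}\sum_{S\subset M_-}\kappa(S)|S|.$$
Equality forces $H\equiv2k$. The solution is then standard by Proposition 3(a). Being two-sided, it is Schwarzschild–de Sitter or Nariai.

(3) If $S$ is the only horizon of $M_-$, part (2) reads $|S|\ge4\pi r^2$. The opposite inequality is [BM, Theorem 1.4], and also follows from Theorem C, which is proved independently below. So equality holds in part (2). ∎

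## 5. Proof of Theorem C

The gradient estimate of Section 3 is sharp only at a horizon of largest surface gravity. We replace it by a distance comparison in a conformal metric for which all horizons are infinitely far away. Conformal distance functions were used for static metrics in [G, Br, R, A]. Here the conformal factor is adapted to the comparison profile.

For a hypersurface in $\operatorname{int}M$ with unit normal $\nu$, write
$$w=\partial_\nu u,\qquad\theta=H/u.$$

**Proposition 5.** *Fix a profile of height $\Phi>1$. Let $\Omega$ be a relatively closed domain in $\operatorname{int}M$ whose relative boundary is a nonempty compact smooth hypersurface $\Gamma$. Let $\nu$ point into $\Omega$. Then the inequalities $w>w_0(u)$ and $\theta<\ell\xi(u)$ cannot both hold on all of $\Gamma$.*

*Proof.* Since $\Phi>1$, the profile functions are smooth on $0\le u\le1$, and $w_0>0$ there.

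**Step 1: the conformal factor.** Put $p=1$ if $\sigma\le0$, and $p=\ell$ if $\sigma>0$. In both cases $pn=\ell+p^2$. Define
$$\gamma=\frac{\ell\xi^2}{n+py}\ge0.$$
The denominator is positive because $y>-1$. By (8),
$$w_0\gamma'=\gamma\Big(-2y+\frac{pny(1+y)}{n+py}\Big)=\gamma\Big((p-2)y+\frac{\ell y^2}{n+py}\Big).$$
This yields the two identities
$$w_0\gamma'=\gamma^2w_0^2-(n+2y)\gamma+\ell\xi^2,\tag{18}$$
$$w_0\gamma'-\Big(1-\frac1\ell\Big)\gamma^2w_0^2=\gamma\,\frac{n(p-2)y+(p-1)^2y^2}{n+py}\ge0.\tag{19}$$
The sign in (19) holds because $y$ has the sign of $\sigma$, so that $(p-2)y\ge0$. In particular $\gamma'\ge0$.

Put $f(u)=u\exp\int_0^ut\gamma(t)\,dt$. Then
$$\frac{f_u}f=\frac1u+u\gamma,\qquad\frac{f_{uu}}f-u\gamma\frac{f_u}f=2\gamma+u\,\partial_u\gamma\ge0.\tag{20}$$
The metric $\check g=f^{-2}g$ is complete on $\operatorname{int}M$, since $f\le C\operatorname{dist}_g(\cdot,\partial M)$.

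**Step 2: a preserved inequality.** Consider a smooth family of $\check g$-parallel hypersurfaces, parametrized by $\check g$-distance $\rho$. All other quantities refer to $g$. We claim that negativity of
$$D=\theta-\ell\xi-\gamma\,(w-w_0)$$
is preserved along each normal geodesic as $\rho$ increases.

The hypersurfaces move with velocity $f\nu$. With $\top$ denoting tangential operators,
$$\partial_\rho H=-\Delta^\top f-f(|A|^2+\mathrm{Ric}_{\nu\nu}),\qquad\nabla_\rho\nu=-\nabla^\top f.$$
Let a dot denote $(uf)^{-1}\partial_\rho$. Using (1), (4) and (20),
$$\dot\theta=\gamma(\mathrm{Ric}_{\nu\nu}+\theta w)-\frac{|A|^2}{u^2}-\frac{f_{uu}}{u^2f}|\nabla^\top u|^2,\qquad\dot w=\mathrm{Ric}_{\nu\nu}-n-\frac{f_u}{uf}|\nabla^\top u|^2.$$
By (20) and $|A|^2\ge H^2/\ell$,
$$\dot\theta-\gamma\dot w\le\gamma(n+\theta w)-\theta^2/\ell.$$
Since $(u^2)^{\cdot}=2w$, the dot derivative of any profile function is $w/w_0$ times its prime derivative. Put $e=w-w_0$ and
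$$\alpha=\ell\xi'-\gamma w_0'=\gamma(n+\ell y)-\ell\xi^2.$$
Then
$$\dot D\le\gamma(n+\theta w)-\theta^2/\ell-(1+e/w_0)(\alpha+\gamma'e).$$
If $\theta$ is replaced by $\bar\theta=\ell\xi+\gamma e$, the right side becomes
$$\frac e{w_0}\Big[\gamma^2w_0^2-(n+2y)\gamma+\ell\xi^2-w_0\gamma'\Big]+e^2\Big[\Big(1-\frac1\ell\Big)\gamma^2-\frac{\gamma'}{w_0}\Big].$$
This is nonpositive by (18) and (19). Since $\theta-\bar\theta=D$, we conclude that
$$\dot D\le\big(\gamma w-(\theta+\bar\theta)/\ell\big)D.$$
The claim follows.

**Step 3: a minimum.** Suppose both inequalities hold on $\Gamma$. Then $D<0$ on $\Gamma$. On $\Omega$ define
$$v=\rho-\tau(u),\qquad\rho=\operatorname{dist}_{\check g}(\cdot,\Gamma),\qquad\tau(u)=-\int_u^1\frac{dt}{f(t)w_0(t)}\le0.$$
By completeness, $v$ attains its minimum at some $x\in\Omega$. On $\Gamma$ we have $\partial_\nu v=(1-w/w_0)/f<0$, so $x\notin\Gamma$.

Take a minimizing $\check g$-geodesic from $\Gamma$ to $x$. We use Calabi's device to handle the cut locus. Near the foot point, bend $\Gamma$ quadratically away from $\Omega$, keeping the tangent plane, and so slightly that $D<0$ still holds there. This adds a positive boundary term to the nonnegative index form of the geodesic. The null vectors of the original form are Jacobi fields that do not vanish at the foot point, so the new form is positive definite. The bent hypersurface therefore has no focal point along the segment, including at $x$.

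Its normal geodesics define a smooth distance function $\tilde\rho$ near $x$. They must cross $\Gamma$, so $\tilde\rho\ge\rho$, with equality at $x$. By Step 2, the level set of $\tilde\rho$ has $D<0$ at $x$.

On the other hand, $\tilde\rho-\tau(u)$ has a local minimum at $x$. The first derivative test gives $\nabla u=w_0\nu$, so $w=w_0$. Using $\nabla\tilde\rho=\nu/f$ and (8), at $x$ we find
$$\Delta\tilde\rho=\frac{u\theta}f-\frac{f_uw_0}{f^2},\qquad\Delta\tau(u)=\frac{u\ell\xi}f-\frac{f_uw_0}{f^2}.$$
The second derivative test gives $\theta\ge\ell\xi$. Hence $D\ge0$ at $x$, a contradiction. ∎

**Proof of Theorem C.** Let $\sigma=\sigma(\kappa)$, and let $s$ be the distance from $S$. The Jacobi operator of $S$ is
$$J=-\Delta_S-\mathrm{Ric}_{\nu\nu}=\tfrac12(-2\Delta_S+R_S-n\ell).$$
Let $\eta$ be its lowest eigenvalue, with eigenfunction $\varphi>0$.

**The inequality.** By (10), we must show that $\eta\ge\ell\kappa\sigma$. This also gives the stability statements, and testing with a constant function gives (3).

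Suppose $\eta<\ell\kappa\sigma$. Choose $\tilde\sigma<\sigma$, close to $\sigma$, with $\eta/\kappa<\ell\tilde\sigma$. By (9), we can then choose $\tilde\kappa<\kappa$ with $\Phi(\tilde\kappa,\tilde\sigma)>1$.

On the graph $\Gamma_\varepsilon=\{s=\varepsilon\varphi\}$ we have
$$H=\varepsilon\eta\varphi+O(\varepsilon^2),\qquad u=\varepsilon\kappa\varphi+O(\varepsilon^2).$$
So $\theta\to\eta/\kappa$ and $w\to\kappa$ uniformly as $\varepsilon\to0$. For the profile $(\tilde\kappa,\tilde\sigma)$, we have $\xi\to\tilde\sigma$ and $w_0\to\tilde\kappa$ on $\Gamma_\varepsilon$. For small $\varepsilon$ this contradicts Proposition 5, with $\Omega$ the side of $\Gamma_\varepsilon$ away from $S$.

**Equality implies that $S$ is Einstein.** If equality holds in (3), then constants are lowest eigenfunctions. Hence $R_S\equiv\ell(n+2\kappa\sigma)$. Let $\mathring{\mathrm{Ric}}_S$ be the trace-free Ricci tensor of $S$, and put $\psi=|\mathring{\mathrm{Ric}}_S|^2/8$. Equations (5) and (6) give
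$$A=s\big(\kappa\sigma I+\tfrac12\mathring{\mathrm{Ric}}_S\big)+O(s^2),\qquad u=\kappa s-\tfrac16\kappa(n+\ell\kappa\sigma)s^3+O(s^4).$$
In particular $\Delta_{g_s}u=O(s^4)$. For the model profile, $\lambda=\kappa s^2/2+O(s^4)$. Using (7) and (8), we obtain
$$H/u-\ell\xi=-\psi s^2/\kappa+O(s^3),\qquad u_s-w_0=O(s^3).$$

Suppose the mean value $\bar\psi$ of $\psi$ is positive. Solve $\Delta_S\chi=\bar\psi-\psi$, and consider the graph $\{s=\varepsilon+\varepsilon^3\chi\}$. Its mean curvature differs from that of the level set of $s$ through the same point by $-\varepsilon^3\Delta_S\chi+O(\varepsilon^4)$. So on this graph
$$\theta-\ell\xi=-\bar\psi\varepsilon^2/\kappa+O(\varepsilon^3),\qquad w-w_0=O(\varepsilon^3).$$
Now change the profile to $(\kappa-\varepsilon^{8/3},\,\sigma-\varepsilon^{7/3})$. By (9), its height exceeds $1$ for small $\varepsilon$. On the graph, $\xi$ changes by $O(\varepsilon^{7/3})$, and $w_0$ changes by $-\varepsilon^{8/3}+O(\varepsilon^4)$. For the new profile, therefore, $\theta<\ell\xi$ and $w>w_0$. This contradicts Proposition 5. Hence $\psi\equiv0$, and $S$ is Einstein.

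**Identification.** Write $g_s=\sum g_{(i)}s^i$ and $u=\sum u_{(i)}s^i$. The initial coefficients are
$$g_{(0)}=g_S,\qquad g_{(1)}=0,\qquad u_{(0)}=0,\qquad u_{(1)}=\kappa.$$
For $i\ge2$, the coefficients of $s^{i-2}$ in (5) and (6) express $\frac{i^2}2g_S^{-1}g_{(i)}$ and $i(i-1)u_{(i)}$ in terms of coefficients of lower index. So the series coincide with those of the model half with surface gravity $\kappa$ and fibre $(S,r(\kappa)^{-2}g_S)$.

By analyticity at the horizon and Lemma 2, the solution is standard. Conversely, every standard solution gives equality in (3). ∎

## 6. Corollary D and an example

**Proof of Corollary D.** In Schwarzschild–de Sitter, $\mathrm{MAX}$ is a sphere. Conversely, suppose $\mathrm{MAX}$ has positive area. By Lemma 1, it has a surface component $\Sigma$.

Ambrozio [A, Theorem B] proved that a three-dimensional static solution with an unstable horizon is simply connected. So $\Sigma$ separates $M$. Since every region contains a horizon, there are exactly two regions, each with one horizon.

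By Theorem C, the unstable horizon has surface gravity $\kappa_+<\sqrt3$. Let $\kappa_-$ be that of the other horizon. Proposition 3(a), applied on both sides of $\Sigma$, gives $k(\kappa_-)\ge-k(\kappa_+)>0$. Thus $\kappa_->\sqrt3$, so the solution is two-sided and is not Nariai. Theorem A(3) applies. ∎

**An example for $n\ge5$.** Let $(M_3,g_3,u)$ be Schwarzschild–de Sitter, and let $\bar g$ be the round metric on $\mathbb S^{n-3}$ with $\mathrm{Ric}=n\bar g$. Then
$$\big(M_3\times\mathbb S^{n-3},\ \tfrac3ng_3+\bar g,\ u\big)$$
solves (1). Its surface gravities are those of $M_3$ multiplied by $\sqrt{n/3}$. So it is two-sided, with one horizon in each region. It is not standard, because the interior level sets of $u$ are not umbilic.
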